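\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Ma}{\mathbf M}
\newcommand{\eps}{\varepsilon}

\title[Higher homology and positive spectrum]{Finiteness and vanishing of higher homology on complete manifolds with positive spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By results of Witten--Yau, X.~Wang and Li--Wang, a complete $n$-manifold with $\Ric\ge-(n-1)$ and $\lambda_1>n-2$ has only one end of infinite volume. We show that $n-2$ is the first of a sequence of sharp thresholds, one for each degree $k>(n+1)/2$. If the $k$-th intermediate Ricci curvature is at least $-k$ and $\lambda_1>(k-1)(n-k)$, then a noncollapsed manifold is built from handles of index less than $k$, and its cycles of dimension at least $k$ satisfy a linear isoperimetric inequality. We also prove a version for collapsed manifolds, a rigidity theorem, a finiteness theorem under hypotheses at infinity, and a converse.
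\end{abstract}

\maketitle

\section*{Introduction}

Witten and Yau \cite{WY} discovered that a positive Yamabe constant at infinity forces the boundary of a conformally compact Einstein manifold to be connected. Cai and Galloway \cite{CG} reached the same conclusion when the Yamabe constant is zero. In both cases the bottom $\lambda_1(M)$ of the spectrum of the Laplacian equals $(n-1)^2/4$, by a theorem of Lee \cite{Lee}. X.~Wang \cite{W1} saw that a much smaller lower bound on $\lambda_1$ is enough, and Li and Wang \cite{LW1} carried his result over to all complete manifolds.

\begin{thm}[X.~Wang, Li--Wang]
Let $M^n$, $n\ge3$, be complete with $\Ric\ge-(n-1)$ and $\lambda_1(M)\ge n-2$. If $M$ has more than one end of infinite volume, then $M=\R\times\Sigma$ with the metric $dt^2+\cosh^2t\,g_\Sigma$, where $\Sigma$ is compact.
\end{thm}

Li and Wang \cite{LW2} later replaced the spectral gap by a weighted Poincar\'e inequality. Lam \cite{Lam} deduced that there are finitely many nonparabolic ends when the curvature bound holds only outside a compact set, and he proved a vanishing theorem for $L^2$ harmonic $1$-forms. For recent splitting and finiteness theorems of this kind, see \cite{APX,CMMR,HW,MP,SWZ}. These results concern ends or $1$-forms, and so they see only the homology of degree $n-1$.

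For hyperbolic manifolds the spectrum is known to control much more. By Sullivan's formula \cite{Su}, $\lambda_1(\Hy^n/\Gamma)$ determines the critical exponent of $\Gamma$ when the latter is at least $(n-1)/2$, and this exponent bounds the homological dimension. In particular, a convex cocompact hyperbolic manifold with $\lambda_1>(k-1)(n-k)$ and $k>(n+1)/2$ has no homology in degrees $\ge k$; see Izeki \cite{Iz}, X.~Wang \cite{W2}, Carron--Pedon \cite{CP} and Kapovich \cite{Ka}. The proofs use the limit set or the full curvature tensor. In variable curvature, Bochner's method gives vanishing theorems for $L^2$ forms of higher degree \cite{Vi}. It needs a lower bound on the Weitzenb\"ock operator, which does not follow from one on the sectional curvature, and it does not detect torsion.

In this article we prove the higher degree theorem under a lower curvature bound alone. Manifolds are connected unless stated otherwise, homology has arbitrary coefficients, and $k$ is an integer with
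\[
\frac{n+1}2<k\le n-1 .
\]
We write $\Ric_k\ge-k$ if $\sum_{i=1}^k\sec(e,e_i)\ge-k$ for all orthonormal vectors $e,e_1,\dots,e_k$. This follows from $\sec\ge-1$. It implies $\Ric\ge-(n-1)$, and is the same condition when $k=n-1$. We call $M$ \emph{noncollapsed} if $\inf_x\vol B(x,1)>0$. An \emph{exhaustion} is a proper function that is bounded below.

\begin{theorem}\label{vanish}
Let $M^n$ be complete with $\Ric_k\ge-k$ and
\[
\lambda_1(M)>(k-1)(n-k).
\]
\begin{enumerate}
\item If $M$ is noncollapsed, it has a Morse exhaustion whose critical points all have index less than $k$. In particular $H_j(M)=0$ for $j\ge k$. Moreover, for every
\[
A>\frac{k-1}{\lambda_1(M)-(k-1)(n-k)},
\]
each compactly supported integral cycle $Z$ of dimension at least $k$ bounds a compactly supported integral current of mass at most $A\,\Ma(Z)$.
\item In general, $M$ is an increasing union of closed smooth domains $N$ of finite volume with the following property. For $j\ge k$ and every compact set $K$, each class in $H_j(N)$ is represented by a cycle in $N\setminus K$.
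\end{enumerate}
\end{theorem}

For $k=n-1$, part (2) is the theorem of Li--Wang in the case $\lambda_1>n-2$ (Remark~\ref{ends}). Our subject is the range $k\le n-2$. The cusp $\Hy^n/\mathbb Z^{n-1}$ shows that (1) needs the noncollapsing assumption.

When the hypotheses hold only near infinity we obtain a finiteness theorem, in the spirit of \cite{LW1,Lam}. Here $\lambda_1(M\setminus K)$ is the infimum of the Rayleigh quotient over $C_c^\infty(M\setminus K)$.

\begin{theorem}\label{finite}
Let $M^n$ be complete, noncompact and noncollapsed. Suppose that, for some compact set $K$, we have $\Ric_k\ge-k$ on $M\setminus K$ and $\lambda_1(M\setminus K)>(k-1)(n-k)$. Then $M$ has a Morse exhaustion with only finitely many critical points of index $\ge k$. In particular $H_j(M;\mathbb Z)$ is finitely generated for $j\ge k$.
\end{theorem}

Corollary~\ref{weight} extends this to weighted Poincar\'e inequalities with slowly varying weight. Next we treat the case of equality. We call $(M,g)$ \emph{conformally compact} if $M$ is the interior of a compact manifold $W$, and $\varphi^2g$ extends to a $C^{3,\alpha}$ metric on $W$ for a smooth defining function $\varphi$ of $\partial W$.

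\begin{theorem}\label{rigid}
Let $M^n$ be complete with $\Ric_k\ge-k$ and $\lambda_1(M)\ge(k-1)(n-k)$. Suppose that $M$ is conformally compact, or that it satisfies the hypotheses of Theorem~\ref{finite}. Then either
\begin{enumerate}
\item $M$ has a Morse exhaustion whose critical points all have index less than $k$; or
\item $\lambda_1(M)=(k-1)(n-k)$, and $M$ is the normal bundle of a closed totally geodesic submanifold $\Sigma^k$, with the metric
\[
dr^2+\cosh^2r\;g_\Sigma+\sinh^2r\;g_{S^{n-k-1}} .
\]
Here the horizontal spaces are those of the normal connection.
\end{enumerate}
If $M$ is conformally compact and (1) holds, then $W$ has a finite decomposition into handles of index less than $k$, and $\pi_i(W,\partial W)=0$ for $i\le n-k$.
\end{theorem}

This has a consequence in the original setting of Witten and Yau.

\begin{cor}\label{einstein}
Let $n\ge6$, and let $M^n$ be conformally compact with $\Ric=-(n-1)$ and with nonnegative Yamabe constant at infinity. If
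\[
\sup\sec<\frac{(n-1)^2(n-2)}{8(n-3)}-(n-1),
\]
then $H_{n-2}(W)=0$ and $\pi_1(\partial W)\to\pi_1(W)$ is an isomorphism.
\end{cor}

Both conclusions fail for the AdS--Schwarzschild metrics on $\R^2\times S^{n-2}$, for which $\sup\sec$ can be arbitrarily close to $(n-1)(n-4)/2$. So the bound in the corollary has the right order in $n$. The same examples show that $\Ric_k$ cannot be replaced by $\Ric$ in Theorem~\ref{vanish}.

Finally, the constants are sharp on every open manifold. Let $h(M)$ be the least integer such that $M$ has a Morse exhaustion with all indices at most $h(M)$. One always has $h(M)\le n-1$.

\begin{theorem}\label{sup}
Let $M^n$, $n\ge2$, be an open manifold and let $h=h(M)$. The supremum of $\lambda_1(M,g)$ over all complete noncollapsed metrics with $\sec\ge-1$ equals $(h-1)(n-h)$ if $h>(n+1)/2$, and equals $(n-1)^2/4$ otherwise.
\end{theorem}

The spectral hypothesis controls only the Laplacian of a function, while a bound on Morse indices requires partial traces of a Hessian. The new step is a transform that passes from one to the other: if $u>0$ and $\Delta u<-(k-1)(n-k)u$, then
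\[
F(x)=-\log\min_y\,u(y)\cosh^{k-1}d(x,y)
\]
has $k$-convex level sets in the barrier sense. Convolutions of this type are familiar from viscosity theory \cite{LL}, and the test fields in our computation are those of Heintze--Karcher \cite{HK}. The link between intermediate Ricci curvature, $k$-convexity and handles is due to Sha \cite{Sha}, Wu \cite{Wu} and Shen \cite{Shen}, who worked with nonnegative curvature.

\section*{Some lemmas}

We put
\[
b=k-1>\frac{n-1}2,\qquad \mu=(k-1)(n-k)=b(n-1-b).
\]
The letter $P$ denotes a tangent $k$-plane, and $\tr_P\nabla^2f$ is the trace of the Hessian on $P$. A smooth function $f$ is \emph{strictly} (\emph{weakly}) \emph{$k$-convex} at $x$ if $\tr_P\nabla^2f$ is positive (nonnegative) for every $P\subset T_xM$. Given $\eta\ge0$, we call $f$ \emph{$\eta$-admissible} at $x$ if
\[
|\nabla f|<b\qquad\text{and}\qquad \tr_P\nabla^2f>\eta\quad\text{for every }P\subset\ker df_x .
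\]
If $f$ is $\eta$-admissible on a compact set, then by compactness of the Grassmannian there is $\Lambda>0$ such that on this set
\begin{equation}\label{Lambda}
\tr_P\nabla^2f+\Lambda\,\big|df|_P\big|^2>\eta\qquad\text{for all }P .
\end{equation}
Hence admissibility is an open condition in $C^2$, and $e^{\Lambda f}$ is strictly $k$-convex on the set. A critical point at which $f$ is admissible has index less than $k$.

The first lemma contains all the geometry.

\begin{lem}\label{two}
Let $\gamma$ be a minimizing geodesic from $x$ to $y$ along which $\Ric_k\ge-k$. Let $u$ be smooth and positive near $y$, with $\Delta u<-(\mu+\eta)u$ at $y$. Suppose that $u\cosh^bd(x,\cdot)$ has a local minimum at $y$. Then near $x$ there are a smooth function $f$, which is $\eta$-admissible at $x$, and a continuous map $x'\mapsto y'$ sending $x$ to $y$, such that
\[
e^{-f(x')}\ge u(y')\cosh^bd(x',y'),
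\]
with equality at $x'=x$.
\end{lem}

\begin{proof}
Let $w=\log u$. If $x=y$, take $y'=x'$ and $f=-w$. At $y$ we have $\nabla w=0$ and $\nabla^2w\ge-bg$, so
\[
\tr_P\nabla^2w\le\Delta w+b(n-k)<-\eta .
\]

Suppose now that $d=d(x,y)>0$. Put $C=\cosh d$, $T=\tanh d$ and $e=\gamma'$, and identify the tangent spaces along $\gamma$ by parallel transport. For small $v\in T_xM$ and $z\in T_yM$, let $L(v,z)$ be the length of the curve $s\mapsto\exp_{\gamma(s)}Y(s)$, where
\[
Y(s)=\frac{\sinh(d-s)\,v+\sinh s\;z}{\sinh d},\qquad 0\le s\le d .
\]
Then $L$ is smooth, $L(0,0)=d$, and $L(v,z)\ge d(\exp_xv,\exp_yz)$. Define
\[
\Psi(v,z)=w(\exp_yz)+b\log\cosh L(v,z).
\]
For $x'=\exp_xv$ we put $y'=\exp_y(Cv)$ and $f(x')=-\Psi(v,Cv)$. The asserted inequality holds, and it remains to check admissibility.

The function $\Psi(0,\cdot)$ has a local minimum at $0$, and $dL(v,z)=\langle z-v,e\rangle$ at the origin. Hence
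\[
\nabla w(y)=-bTe,\qquad \nabla f(x)=bTe .
\]
Thus $|\nabla f|<b$ and $\ker df_x=e^\perp$. Fix $P\subset e^\perp$, and let $Q$ be its orthogonal complement in $e^\perp$. Let $\kappa_P(s)$ be the sum of $\sec(e,v)+1$ at $\gamma(s)$ over an orthonormal basis of $P$, and define $\kappa_Q$ likewise. The curvature assumption gives
\[
\kappa_P\ge0,\qquad\kappa_P+\kappa_Q\ge0 .
\]

When $Y\perp e$, the first variation of length vanishes and the second variation is
$\int_0^d\big(|Y'|^2-\sec(e,Y)|Y|^2\big)ds$. The pair $(v,Cv)$ corresponds to $Y=\cosh s\;v$. Summing over an orthonormal basis of $P$, we get
\[
-\tr_P\nabla^2f=C^2\tr_P\nabla^2w+kb(C^2-1)-bT\int_0^d\kappa_P\cosh^2s\,ds .
\]
The pair $(0,Cz)$ corresponds to $Y=T^{-1}\sinh s\;z$. Since $\Psi(0,\cdot)$ has a local minimum, summing over an orthonormal basis of $Q$ gives
\[
0\le C^2\tr_Q\nabla^2w+(n-1-k)bC^2-bT\int_0^d\kappa_Q\frac{\sinh^2s}{T^2}\,ds .
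\]
Finally $L(0,\tau Ce)=d+\tau C$, so
\[
0\le C^2\nabla^2w(e,e)+b .
\]
For $0\le s\le d$ we have $\sinh s\le T\cosh s$, and therefore
\begin{equation}\label{sign}
\kappa_P\cosh^2s+\kappa_Q\frac{\sinh^2s}{T^2}
=\kappa_P\Big(\cosh^2s-\frac{\sinh^2s}{T^2}\Big)+(\kappa_P+\kappa_Q)\frac{\sinh^2s}{T^2}\ge0 .
\end{equation}
Add the three relations, and use $k-1=b$ and $C^2|\nabla w|^2=b^2(C^2-1)$. The result is
\[
-\tr_P\nabla^2f\le C^2\Delta w+(n-1)bC^2-b^2
=C^2\Big(\frac{\Delta u}u+\mu\Big)<-\eta .\qedhere
\]
\end{proof}

A continuous function $F$ is \emph{$\eta$-admissible in the barrier sense} at $x$ if there is a smooth $f\le F$ near $x$, with $f(x)=F(x)$, which is $\eta$-admissible at $x$. The next lemma adapts Richberg's patching argument \cite{Ri} to this condition.

\begin{lem}\label{smooth}
Let $F$ be continuous on a complete manifold, and $\eta$-admissible in the barrier sense outside a compact set $K$. Then there is a Morse function $f$ with $F<f<F+2$ which is $\eta$-admissible outside a compact set, and everywhere if $K$ is empty.
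\end{lem}

\begin{proof}
For each $x$ we choose a ball $U_x$ of radius at most $1$ centered at $x$, a smooth function $f_x$ on $\overline U_x$ and a number $\delta_x>0$ such that
\[
f_x\le F+1,\qquad f_x<F\text{ on }\partial U_x,\qquad f_x(x)-\delta_x>F(x).
\]
This is possible by continuity. If $x\notin K$, we require in addition that $|\nabla f_x|<b$ and that $f_x$ satisfy \eqref{Lambda} on $\overline U_x$ with $\Lambda=1/\delta_x$. To achieve this, take a barrier, subtract a small multiple of $d(x,\cdot)^2$, and add $2\delta_x$ with $\delta_x$ small.

Select a locally finite subfamily $(U_i,f_i,\delta_i)$ such that the sets $\{f_i-\delta_i>F\}$ cover $M$. Let $\theta=0$ on $(-\infty,0]$ and $\theta'(\tau)=c\,e^{\tau-1/\tau}$ for $\tau>0$, with $c$ chosen so that $\theta(1)=1$. Then $\theta$ is smooth and $\theta''\ge\theta'\ge0$. The function
\[
E(x,\tau)=\sum_{i:\,x\in U_i}\theta\Big(\frac{f_i(x)-\tau}{\delta_i}\Big)
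\]
is smooth on $\{\tau>F(x)\}$, because there the $i$-th term vanishes near $\partial U_i$. It exceeds $1$ for $\tau$ close to $F(x)$, it vanishes for $\tau\ge F(x)+1$, and $\partial_\tau E<0$ where $E>0$. So $E(x,f(x))=1$ defines a smooth function with $F<f<F+1$.

Let $x$ lie at distance more than $1$ from $K$, and put $a_i=\delta_i^{-1}\theta'((f_i-f)/\delta_i)$. Differentiating once gives $(\sum a_i)\,df=\sum a_i\,df_i$, so $|\nabla f|<b$. Differentiating again gives, for $P\subset\ker df$,
\[
\Big(\sum a_i\Big)\tr_P\nabla^2f\ge\sum a_i\Big(\tr_P\nabla^2f_i+\delta_i^{-1}\big|df_i|_P\big|^2\Big)>\eta\sum a_i .
\]
A small perturbation in the strong $C^2$ topology makes $f$ a Morse function.
\end{proof}

The last lemma supplies the function $u$.

\begin{lem}\label{super}
Let $M$ be complete and noncompact, with $\Ric\ge-(n-1)$ outside a compact set $K$. Let $\mu<\lambda<\lambda_1(M\setminus K)$, and let $r$ be the distance from $K\cup\{o\}$ for a fixed point $o$. There is a smooth positive function $u\in L^2(M)$ such that:
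\begin{enumerate}
\item $\Delta u=-\lambda u$ outside a compact set, and $\Delta u\le-\lambda u$ everywhere if $K$ is empty;
\item $u\ge ce^{-\beta r}$ for some $c>0$ and $\beta<b$;
\item $u\to0$ at infinity if $M$ is noncollapsed.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\lambda'=\lambda_1(M\setminus K)$. Choose smooth functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ has compact support and $\chi_2=0$ near $K$. If $K$ is empty take $\chi_1=0$. Put $q=\lambda'\chi_1^2+|\nabla\chi_1|^2+|\nabla\chi_2|^2$. For $\phi\in C_c^\infty(M)$,
\[
\int|\nabla\phi|^2+q\phi^2=\int|\nabla(\chi_1\phi)|^2+|\nabla(\chi_2\phi)|^2+\lambda'\chi_1^2\phi^2\ge\lambda'\int\phi^2 .
\]
So $\mathcal L=-\Delta+q-\lambda$ has a positive lower bound. Let $u=\mathcal L^{-1}\psi$ for some nonzero $\psi\in C_c^\infty(M)$ with $\psi\ge0$. Then $u\in W^{1,2}(M)$ is smooth and positive, and (1) holds.

The Laplacian comparison theorem gives $\Delta r\le(n-1)\coth r$ weakly on $\{r>0\}$, and hence $\vol\{r\le R\}=O(e^{(n-1)R})$. Choose $\beta\in(\frac{n-1}2,b)$ so close to $b$ that $\beta(n-1-\beta)<\lambda$. Then $e^{-\beta r}\in W^{1,2}(M)$, and $\mathcal Le^{-\beta r}\le0$ weakly on $\{r>R\}$ for large $R$. Choose $c$ with $ce^{-\beta r}<u$ on $\{r\le R\}$. Then $(ce^{-\beta r}-u)_+$ is a subsolution of $\mathcal L$ in $W^{1,2}(M)$, so it vanishes. This proves (2).

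For $x$ outside a compact set, the mean value inequality \cite{Li} gives
\[
u(x)^2\le\frac{c(n,\lambda)}{\vol B(x,1)}\int_{B(x,1)}u^2 ,
\]
and (3) follows.
\end{proof}

For a continuous function $u$ satisfying (2) we define
\[
F_u(x)=-\log\min_y\,u(y)\cosh^bd(x,y).
\]
The minimum is attained because $\beta<b$. The function $F_u$ is $b$-Lipschitz, and
\begin{equation}\label{lower}
F_u\ge-\log u .
\end{equation}
Let $y$ be a minimizer for $x$. If the hypotheses of Lemma~\ref{two} hold for $x$ and $y$, then the function $f$ of that lemma is a barrier for $F_u$ at $x$. So $F_u$ is $\eta$-admissible in the barrier sense there.

\section*{Finitely many handles of high index}

\begin{proof}[Proof of Theorem~\ref{finite}]
Take $u$ from Lemma~\ref{super}. It is bounded and tends to zero, so $F_u$ is an exhaustion by \eqref{lower}. Choose $R$ such that $\Delta u=-\lambda u$ on $\{r>R\}$. Let $y$ be a minimizer for $x$, and suppose that a minimizing geodesic from $x$ to $y$ meets $\{r\le R\}$. Then $d(x,y)\ge r(x)+r(y)-2R$, and so
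\[
\sup u\ge u(y)\cosh^bd(x,y)\ge c'e^{br(x)}e^{(b-\beta)r(y)}\ge c'e^{br(x)} .
\]
This is impossible when $r(x)$ is large. Hence Lemma~\ref{two} applies with $\eta=0$ for all $x$ outside a compact set.

By Lemma~\ref{smooth}, $M$ has a Morse exhaustion that is $0$-admissible outside a compact set. All but finitely many of its critical points have index less than $k$. If $N$ is a large sublevel set, then $H_j(M,N)=0$ for $j\ge k$, so $H_j(N)\to H_j(M)$ is onto.
\end{proof}

Following \cite{LW2}, we say that $M$ has property $(\mathcal P_\rho)$ if $\int\rho\phi^2\le\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty(M)$ and the metric $\rho g$ is complete. For $k=n-1$, the constant $k/\mu$ below is the constant $\frac{n-1}{n-2}$ of \cite{LW2,Lam}.

\begin{cor}\label{weight}
Let $M$ have property $(\mathcal P_\rho)$ with $\rho$ smooth and positive. Suppose that $\rho g$ is noncollapsed and that $\rho^{-3/2}|\nabla\rho|+\rho^{-2}|\nabla^2\rho|\to0$ at infinity. If
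\[
\Ric_k\ge-(1-\eps)\frac{k}{(k-1)(n-k)}\,\rho
\]
outside a compact set for some $\eps\in(0,1)$, then the conclusion of Theorem~\ref{finite} holds.
\end{cor}

\begin{proof}
The sectional curvature of $\rho g$ is $\rho^{-1}\sec_g+o(1)$ at infinity. Apply the weighted Poincar\'e inequality to $\rho^{(n-2)/4}\phi$. In the $L^2$ norms of $\rho g$, this gives $\|\phi\|\le\|\nabla\phi\|+o(1)\|\phi\|$ for $\phi$ supported far out. So outside a large compact set, $\rho g$ has $\Ric_k\ge-(1-\eps/2)k/\mu$ and $\lambda_1>1-\eps/2$. Rescale and apply Theorem~\ref{finite}.
\end{proof}

\begin{rem}
Theorem~\ref{vanish} does not extend to arbitrary weights when $n-k\ge3$. Indeed $S^k\times\R^{n-k}$ has $\sec\ge0$, and it has property $(\mathcal P_\rho)$ by Hardy's inequality.
\end{rem}

\section*{Vanishing theorems in high degrees}

\begin{proof}[Proof of Theorem~\ref{vanish}]
Fix $\eta>0$ and $\lambda$ with $\mu+\eta<\lambda<\lambda_1(M)$, and take $u$ from Lemma~\ref{super} with $K$ empty. By Lemmas~\ref{two} and~\ref{smooth}, there is a Morse function $f>F_u\ge-\log u$ that is $\eta$-admissible on all of $M$. Let $N=\{f\le t\}$ for a regular value $t$. Since $u\in L^2$, the domain $N$ has finite volume.

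\smallskip
(1) Here $u\to0$, so $f$ is an exhaustion. All its critical points have index less than $k$.

For the filling inequality, choose $\eta$ with $b/\eta\le A$, and $t$ so large that the compact set $N$ contains the $j$-cycle $Z$. Let $\phi=e^{\Lambda f}$, with $\Lambda$ as in \eqref{Lambda} on $N$. The trace of $\nabla^2\phi$ on any $k$-plane, and hence on any $j$-plane, is at least
\[
\eta\Lambda\phi\ge\frac\eta b\,|\nabla\phi| .
\]
The flow of $-\nabla\phi$ preserves $N$. Let $Z_s$ be the image of $Z$ at time $s$. By the first variation formula,
\[
\frac d{ds}\Ma(Z_s)\le-\eta\Lambda\int\phi\,d\|Z_s\|\le-\frac\eta b\int|\nabla\phi|\,d\|Z_s\| .
\]
The first inequality shows that $\Ma(Z_s)\to0$. The second shows that the current swept out up to time $s$, whose boundary is $Z-Z_s$, has mass at most $\frac b\eta(\Ma(Z)-\Ma(Z_s))$. For large $s$, the isoperimetric inequality for small cycles in a compact set \cite{FF} gives a filling of $Z_s$ with mass $O(\Ma(Z_s)^{1+1/j})$, which is at most $\frac b\eta\Ma(Z_s)$. The sum of the two currents is the required filling.

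\smallskip
(2) Now $N$ need not be compact, and we apply Morse theory to a second function. Since the Ricci curvature is bounded below, there is a smooth exhaustion $\varrho\ge0$ with $|\nabla\varrho|$ and $|\Delta\varrho|$ bounded \cite[Chapter I]{SY}. Also $|\nabla\log u|$ is bounded, by the Cheng--Yau estimate \cite{CY}. So for small $\eps>0$, the function $u_1=ue^{\eps\varrho}\ge u$ satisfies $\Delta u_1<-\mu u_1$. Lemmas~\ref{two} and~\ref{smooth} give a function $f_1<F_{u_1}+2$ that is $0$-admissible on $M$.

Let $x\in N$ and $R>0$. Separating the points $y$ with $\varrho(y)>R$ from the others, and using $F_u(x)\le t$, we find
\[
F_{u_1}(x)\le\max\big\{t-\eps R,\ c_R-b\log\cosh d(x,\{\varrho\le R\})\big\}.
\]
Hence $f_1\to-\infty$ at infinity in $N$. After a small perturbation, $f_1$ is a Morse function on $N$, it has no critical points on $\partial N$, and its restriction to $\partial N$ is a Morse function.

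Let $\tau$ be a regular value of $f_1$ and of $f_1|_{\partial N}$. By Morse theory on manifolds with boundary \cite{Br}, $N$ is obtained up to homotopy from $N\cap\{f_1\le\tau\}$ by attaching finitely many cells. There is one cell for each interior critical point above $\tau$, and its dimension is the index, which is less than $k$. There is also one for each point of $\partial N$ above $\tau$ at which $df_1=-a\,df$ with $a>0$, and its dimension is the index of $f_1|_{\partial N}$. At such a point $T\partial N=\ker df=\ker df_1$, and the Hessian of $f_1|_{\partial N}$ is the restriction of $\nabla^2f_1+a\nabla^2f$. This has positive trace on every $k$-plane in $T\partial N$, so the index is again less than $k$.

Therefore $H_j(N\cap\{f_1\le\tau\})\to H_j(N)$ is onto for $j\ge k$. It remains to take $\tau<\min_Kf_1$.
\end{proof}

\begin{rem}\label{ends}
Let $k=n-1$, and suppose that a closed hypersurface $Z$ divides $M$ into two parts of infinite volume. Choose $N\supset Z$ as in (2). Each part contains a point outside $N$, and a path $K$ joining these two points has odd intersection number with $Z$. So $Z$ is not homologous modulo $2$ in $N$ to a cycle in $N\setminus K$. This contradicts (2), and so $M$ has at most one end of infinite volume.
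\end{rem}

To treat equality we use the set on which strict convexity is impossible. This idea comes from complex analysis and calibrated geometry \cite{ST,HL}.

\begin{proof}[Proof of Theorem~\ref{rigid}]
Let $\mathcal C$ be the cone of smooth nonnegative weakly $k$-convex functions on $M$. It contains an exhaustion $f_0$ that is strictly $k$-convex outside a compact set. Under the hypotheses of Theorem~\ref{finite}, take a sufficiently convex function of the exhaustion found in its proof. If $M$ is conformally compact, take a convex function of $1/\varphi$, using
\[
\nabla^2(1/\varphi)=\varphi^{-1}\big(|d\varphi|^2_{\varphi^2g}\,g+O(\varphi)\big).
\]
Let $\Sigma$ be the set of points at which no member of $\mathcal C$ is strictly $k$-convex. It is compact. Adding to $f_0$ a rapidly convergent series of members of $\mathcal C$, we obtain an exhaustion $f_1\in\mathcal C$ that is strictly $k$-convex on $M\setminus\Sigma$.

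Suppose first that $\Sigma$ is empty. A Morse perturbation of $f_1$ gives (1). In the conformally compact case, first add $\chi(1/\varphi)\in\mathcal C$, where $\chi$ grows so fast that the sum increases strictly along the gradient lines of $1/\varphi$ near $\partial W$. Large sublevel sets are then diffeomorphic to $W$. Turning the resulting decomposition upside down, we obtain $W$ from a collar of $\partial W$ by attaching handles of index greater than $n-k$. Hence $\pi_i(W,\partial W)=0$ for $i\le n-k$.

From now on $\Sigma$ is nonempty, and $r=d(\cdot,\Sigma)$.

\smallskip
\emph{Step 1: if $f$ is $0$-admissible at $x\in\Sigma$, then $f|_\Sigma$ has no local maximum at $x$.} Suppose that it has one. Replace $f$ by $e^{\Lambda f}-e^{\Lambda f(x)}-\eps\,d(x,\cdot)^2$. We may then assume that $f$ is strictly $k$-convex on a closed ball $\overline B$ about $x$, that $f(x)=0$, and that $f<0$ at the other points of $\Sigma\cap\overline B$. Take a smaller concentric ball $B'$, and $\delta>0$ with $f<-2\delta$ on $\Sigma\cap(\overline B\setminus B')$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,-\delta]$ and $\chi'(0)>0$. Let $\zeta\in C_c^\infty(B)$ be nonnegative and equal to $1$ near $\overline{B'}$.

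The function $\zeta\chi(f)$ is weakly $k$-convex near $\Sigma$ and strictly so at $x$. The set where it fails to be weakly $k$-convex is relatively compact in $M\setminus\Sigma$. So adding a large multiple of $f_1$ gives a member of $\mathcal C$ that is strictly $k$-convex at $x$. This contradicts $x\in\Sigma$.

\smallskip
\emph{Step 2: $\phi=\cosh^{-b}r$ is an eigenfunction.} Let a smooth function $u$ touch $\phi$ from above at $y$, and let $x\in\Sigma$ be a nearest point to $y$. Then $u(y')\cosh^bd(x',y')\ge1$ for $x'\in\Sigma$ and $y'$ near $y$, with equality at $(x,y)$. If $\Delta u<-\mu u$ at $y$, Lemma~\ref{two} gives a function that is $0$-admissible at $x$ and whose restriction to $\Sigma$ has a local maximum at $x$. This contradicts Step 1.

Thus $\Delta\phi\ge-\mu\phi$ in the viscosity sense, and hence in the sense of distributions \cite{Is}. Since $2b>n-1$, volume comparison gives $\phi\in W^{1,2}(M)$. Therefore $\int|\nabla\phi|^2\le\mu\int\phi^2$. As $\lambda_1(M)\ge\mu$, the function $\phi$ minimizes the Rayleigh quotient. So $\lambda_1(M)=\mu$, $\phi$ is smooth, and $\Delta\phi=-\mu\phi$.

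\smallskip
\emph{Step 3: the metric.} It follows that $r^2$ is smooth on $M$. The map $y\mapsto\exp_y(-\frac12\nabla r^2)$ is a smooth retraction onto $\Sigma$, so $\Sigma$ is a closed connected submanifold. The gradient lines of $r$ are the normal geodesics, so the normal exponential map is a diffeomorphism. The equation for $\phi$ reads
\begin{equation}\label{lap}
\Delta r=k\tanh r+(n-k-1)\coth r .
\end{equation}
Letting $r\to0$ shows that $\Sigma$ is minimal and has dimension $k$.

Consider a normal geodesic of length $d$ starting at $x\in\Sigma$. Use the notation of Lemma~\ref{two} with $P=T_x\Sigma$. Apply the index lemma for $\Sigma$ to the fields $(\cosh s/\cosh d)\,v$ and $(\sinh s/\sinh d)\,z$, where $v$ and $z$ run over orthonormal bases of $P$ and $Q$. Since $\Sigma$ is minimal, the boundary terms add up to zero, and we get
\[
\Delta r\le kT+\frac{n-k-1}T-\frac1{C^2}\int_0^d\Big(\kappa_P\cosh^2s+\kappa_Q\frac{\sinh^2s}{T^2}\Big)ds .
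\]
By \eqref{sign} and \eqref{lap}, equality holds. So each of these fields is a $\Sigma$-Jacobi field. The initial conditions show that $\Sigma$ is totally geodesic, and the Jacobi fields give the metric in (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{einstein}]
By \cite{Lee}, $\lambda_1(M)=(n-1)^2/4$. The Einstein equation gives $\Ric_{n-2}\ge-(n-2)\kappa$, where $\kappa=(n-1+\sup\sec)/(n-2)$. The metric $\kappa g$ has $\Ric_{n-2}\ge-(n-2)$, and by hypothesis its $\lambda_1$ exceeds $2(n-3)$. Apply Theorem~\ref{rigid} with $k=n-2$.
\end{proof}

\section*{Sharpness of the constants}

Let $B$ be a $j$-dimensional manifold, let $p=n-j\ge1$, and let $t$ be the distance from a point of $\Hy^p$. On $\Hy^p\times B$ consider
\begin{equation}\label{tube}
g=g_{\Hy^p}+\cosh^2t\;g_B .
\end{equation}
Since $\nabla^2\cosh t=\cosh t\;g_{\Hy^p}$, the warped product formulas give
\[
\sec(e_1,e_2)+1=\cosh^2t\,\big(\sec_B(e_1',e_2')+1\big)\,|e_1'\wedge e_2'|_B^2 .
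\]
Here $e_1,e_2$ are orthonormal and $e_1',e_2'$ are their projections to $B$. So $\sec_B\ge-1$ implies $\sec\ge-1$. If $\psi>0$ is a function on $B$ and $u=\psi\cosh^{-\beta}t$, then
\begin{equation}\label{tubelap}
\frac{\Delta u}u=-\beta p+\beta(\beta+1-j)\tanh^2t+\frac1{\cosh^2t}\frac{\Delta_B\psi}\psi .
\end{equation}
Let $B$ be closed, with $j=k$ and $\sec_B\ge-1$. Taking $\beta=k-1$ and $\psi=1$, we get a positive $L^2$ eigenfunction with eigenvalue $\mu$. So case (2) of Theorem~\ref{rigid} occurs for every $k$.

We now use \eqref{tube} to attach handles, in analogy with the constructions of Gromov--Lawson \cite{GL} and Sha \cite{Sha2}.

\begin{proof}[Proof of Theorem~\ref{sup}]
The upper bound $(n-1)^2/4$ is Cheng's theorem \cite{Ch}. If $h>(n+1)/2$, then Theorem~\ref{vanish} with $k=h$ gives the upper bound $(h-1)(n-h)$.

For the lower bound, put $\beta=\max\{h-1,\frac{n-1}2\}$ and $\lambda=\beta(n-1-\beta)$, and fix $\eps>0$. Let $W$ be a compact, possibly disconnected, manifold with boundary. Consider a metric $g$ on its interior and a defining function $\varphi$, such that $\bar g=\varphi^2g$ is a smooth metric on $W$ and $|d\varphi|_{\bar g}=1$ on $\partial W$. We call $(g,\varphi)$ \emph{good} if
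\[
\sec\ge-1-\eps,\qquad \Delta\varphi^\beta\le-(\lambda-\eps)\varphi^\beta,
\]
and every unit ball has at least half the volume of the Euclidean unit ball. Hyperbolic space with $\varphi=1/\cosh t$ is good, by \eqref{tubelap} with $j=0$. This provides the $0$-handles. We show that a handle of index $1\le j\le h$ can be attached to a good pair by a change made arbitrarily close to $\partial W$.

\smallskip
\emph{Step 1: prescribing the boundary metric.} Use $z=\varphi$ as a collar coordinate, so that $\bar g=a^2dz^2+g_z$ with $a=1$ on $\partial W$. For every metric of the form $z^{-2}\bar g$, and for $\bar g$-orthonormal vectors $e_1,e_2$,
\begin{align*}
\sec(e_1,e_2)&=-|dz|_{\bar g}^2+z\big(\bar\nabla^2z(e_1,e_1)+\bar\nabla^2z(e_2,e_2)\big)+z^2\,\overline{\sec}(e_1,e_2),\\
z^{-\beta}\Delta z^\beta&=-\lambda|dz|^2_{\bar g}+\beta z\bar\Delta z .
\end{align*}
Given a metric $g_0$ on $\partial W$, replace $\bar g$ by $(1-\chi)\bar g+\chi\,(dz^2+g_0)$. Here $\chi(z)\in[0,1]$ equals $1$ near $0$, vanishes for $z\ge\delta$, and satisfies $|z\chi'|+|z^2\chi''|\le\delta$. In the altered region, the two expressions above are $-1+O(\delta)$ and $-\lambda+O(\delta)$. Unit balls that meet this region are almost isometric to hyperbolic ones. So the new pair is good for small $\delta$, and $g=z^{-2}(dz^2+g_0)$ near $\partial W$.

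\smallskip
\emph{Step 2: the handle.} Choose $g_0=g_{S^{j-1}}+|dx|^2$ on the attaching region $S^{j-1}\times D^p$, where $p=n-j$. Write $|(x,z)|=e^{-s}$ and $\cosh t=e^{-s}/z$. For large $s_0$, on $\{s>s_0\}$ we have
\[
g=g_{\Hy^p}+\cosh^2t\,\big(ds^2+\alpha(s)^2g_{S^{j-1}}\big),\qquad\varphi=\frac1{\alpha(s)\cosh t},
\]
with $\alpha=e^s$. Alter $\alpha$ for $s>s_0+2$ so that $\sigma=\alpha'/\alpha$ decreases from $1$ to $0$, with $|\sigma'|\le\delta$. Once $\alpha$ is constant, close the resulting cylinder with a rotationally symmetric $j$-disc of nonnegative curvature, scaled from a fixed one. Extend $\alpha$ as a constant over this disc.

The metric now has the form \eqref{tube}, where $B$ is an open $j$-disc. Before the cap, the radial and tangential curvatures of $B$ are $-\sigma'-\sigma^2$ and $\alpha^{-2}-\sigma^2$. Hence $\sec_B\ge-1$, and so $\sec\ge-1$. For $\psi=\alpha^{-\beta}$, since $\beta\ge j-1$,
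\[
\frac{\Delta_B\psi}\psi=-\beta\sigma'+\beta(\beta+1-j)\sigma^2\le\beta\delta+\beta(\beta+1-j).
\]
By \eqref{tubelap}, $\Delta\varphi^\beta\le-(\lambda-\beta\delta)\varphi^\beta$.

For large $s_0$ and small $\delta$, unit balls in $B$ are almost isometric to unit balls in space forms of curvature in $[-1,0]$. So the new unit balls are almost isometric to unit balls in simply connected manifolds of nonpositive curvature, and the volume condition holds.

Finally, $\cosh^{-2}t\;g_{\Hy^p}$ is the round metric of a hemisphere $S^p_+$, and $1/\cosh t$ is its height function. Thus $(g,\varphi)$ is a good pair on the manifold obtained by removing a neighborhood of the attaching sphere and gluing in $D^j\times S^p_+$. This manifold is $W$ with the prescribed handle attached.

\smallskip
\emph{Step 3: the limit.} Write $M=\bigcup W_i$, where $W_{i+1}$ arises from $W_i$ by attaching one handle of index at most $h$, and carry out the attachments in order. After the $i$-th, choose a compact set $K_i$ whose complement is a collar and which contains the unit neighborhood of $K_{i-1}$. Make all later changes outside the unit neighborhood of $K_i$. The process either stops or converges, and it gives a complete noncollapsed metric on $M$.

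This metric has $\sec\ge-1-\eps$. It carries a positive function $\varphi^\beta$ with $\Delta\varphi^\beta\le-(\lambda-\eps)\varphi^\beta$, so $\lambda_1\ge\lambda-\eps$. Multiply the metric by $1+\eps$ and let $\eps\to0$.
\end{proof}

\end{document}
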